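\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{parag}[thm]{}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\restr}[2]{\left. #1 \right|_{#2}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\PSL}{PSL}
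\DeclareMathOperator{\SL}{SL}

\title{Wahl maps and extensions of modular and Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every congruence modular or Shimura curve of large
enough genus has a surjective Wahl map, so that its canonical model is
a hyperplane section only of cones. This follows from an inequality,
valid for all curves with non-surjective Wahl map, which bounds the
spectral gap of a hyperbolic metric in terms of the area of its thin
part. For curves of genus $g$ on $K3$ surfaces we show that the
spectral gap is at most $3\sqrt2/\sqrt{g-1}$, whatever the thin part.
In particular no congruence curve of genus larger than $318$ lies on a
$K3$ surface.
\end{abstract}

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\geq2$. Its
\emph{Wahl map} is
\[
 \Phi_C:\ \textstyle\bigwedge^2H^0(C,K_C)\longrightarrow H^0(C,3K_C),
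 \qquad f\,dz\wedge h\,dz\longmapsto (fh'-hf')\,dz^3 .
\]
It is not surjective if $C$ lies on a $K3$ surface \cite{W87,BM87},
or if the canonical model of $C$ is \emph{extendable}, i.e., is a
hyperplane section of a surface which is not a cone \cite{L92}.
On the other hand it is surjective for the general curve of genus
$g\geq10$, $g\neq11$ \cite{CHM88,V92}, and for suitable complete
intersections \cite{W87}.

These surjectivity results use either a generality assumption or the
equations of the curve. They do not apply to the modular curves
$X_0(N)$, $X_1(N)$, $X(N)$, nor to Shimura curves, which have no
moduli and are given by uniformization. To our knowledge it has been
an open problem whether such curves have surjective Wahl map when the
genus is large, and even whether infinitely many of them lie on $K3$
surfaces. In terms of modular forms, the first question asks whether
the first Rankin--Cohen brackets of weight $2$ cusp forms span all the
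weight $6$ forms which are holomorphic as cubic differentials.
It is known that the gonality of these curves grows linearly with the
genus \cite{Z87,A96}, but no bound on the gonality or on the Clifford
index can decide the matter, since $K3$ surfaces contain
Brill--Noether--Petri general curves of every genus \cite{La86}.

We answer both questions in Theorem~\ref{T:main}: \emph{all congruence
curves of large enough genus have surjective Wahl map, and those of
genus at least $319$ lie on no $K3$ surface}. We do not compute the
threshold in the first statement, and we do not list the exceptions.

Both assertions come from general restrictions on the hyperbolic
geometry of extendable curves. Let $\lambda_1$ be the spectral gap of
a hyperbolic metric on $C$, possibly with cusps and elliptic points,
let $v$ be its area, and let $\theta_R$ be the proportion of the area
on which the injectivity radius is less than $R$.
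If $\Phi_C$ is not surjective, we prove in Theorem~\ref{T:wahl} that
\[
 \lambda_1\ \leq\ 9\Bigl(\frac1{\log\cosh(R/2)}+2\theta_R+\frac{8\pi}v\Bigr)
 \qquad\text{for all } R>0 .
\]
If $C$ lies on a $K3$ surface and $g\geq4$, we prove in
Theorem~\ref{T:K3} that
\[
 \lambda_1\ \leq\ \frac{3\sqrt2}{\sqrt{g-1}} .
\]
For a Brill--Noether general curve, the bound on $\lambda_1$ that Yang
and Yau \cite{YY80} derive from the gonality does not tend to zero.

The link between extensions and metrics is provided by vector bundles
with many sections. We integrate an element of the dual of the cokernel
of $\Phi_C$ to a surface, by the theorem of Wahl and
Arbarello--Bruno--Sernesi \cite{W97,ABS17,CDS20}. On this surface we
consider the bundles attached to pencils by Lazarsfeld \cite{La86},
whose restrictions to $C$ were related to the Wahl map by Voisin
\cite{V92}. We analyse them with Bogomolov's inequality, in the manner
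of Reider \cite{R88} and Donagi--Morrison \cite{DM89}, and find that
$C$ has either small gonality or a very special semistable bundle of
rank at most $2$. The former is incompatible with a spectral gap. The
latter is incompatible with a small thin part, by a variant of the
limit multiplicity estimate of DeGeorge and Wallach \cite{DW78}.
For $K3$ surfaces we use instead bundles of rank about $\sqrt g$,
together with the eigenvalue estimate of Bourguignon--Li--Yau
\cite{BLY94}, as extended to Grassmannians by Arezzo--Ghigi--Loi
\cite{AGL07} and Biliotti--Ghigi \cite{BG13}.

The paper is arranged in this way. Section~\ref{S:hyp} fixes the
notation and contains the eigenvalue estimate.
Section~\ref{S:ext} treats special bundles on extendable curves, and
\S\ref{S:thick} bounds their sections in terms of the metric.
Curves on $K3$ surfaces are the subject of \S\ref{S:K3}, and
the application to congruence curves is given in \S\ref{S:cong}.

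\section{Hyperbolic metrics and their first eigenvalue}\label{S:hyp}

\begin{parag}\label{p:lattice}
Let $\Gamma\subset\PSL_2(\R)$ be a lattice, $Y_\Gamma=\Gamma\backslash\HH$,
and let $X_\Gamma$ be the smooth projective curve obtained by adding
the cusps to $Y_\Gamma$. Every curve of genus $g\geq2$ is of this form.
We use the following notation:
\begin{itemize}
\item[--] $\omega$ is the area form of the metric of curvature $-1$,
 and $v=\int_{Y_\Gamma}\omega$; if $g$ is the genus of $X_\Gamma$, then
 $v\geq4\pi(g-1)$ by Gauss--Bonnet;
\item[--] $\lambda_1$ is the infimum of the spectrum of the Laplacian
 on the functions of mean zero in $L^2(Y_\Gamma)$;
\item[--] for $R>0$, the \emph{thick part} $T_R\subset Y_\Gamma$ is the
 image of the set of those $z\in\HH$ such that $d(z,\gamma z)\geq2R$
 for all $\gamma\in\Gamma\setminus\{1\}$; it is compact and contains no
 elliptic point;
\item[--] $\theta_R=1-\area(T_R)/v$.
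\end{itemize}
\end{parag}

\begin{parag}\label{p:Lambda}
The energy $\int_C|df|^2$ of a smooth real function on a curve $C$
depends only on the conformal structure. For a probability measure
$\nu$ on $C$, let $\lambda(C,\nu)$ be the largest constant such that
\[
 \lambda(C,\nu)\Var_\nu(f)\leq\int_C|df|^2
\]
for all smooth $f$, where $\Var_\nu(f)=\min_{c\in\R}\int(f-c)^2d\nu$.
Let $\Lambda(C)$ be the supremum of $\lambda(C,\nu)$ over all $\nu$
having bounded density with respect to a smooth area form.
We shall need two properties of this invariant.

(1) One has $\lambda_1v\leq\Lambda(X_\Gamma)$. Indeed a smooth function
$f$ on $X_\Gamma$ is bounded and of finite energy on $Y_\Gamma$. If
$K\subset Y_\Gamma$ is a compact set of positive area without elliptic
points, and $\nu$ is the normalized restriction of $\omega$ to $K$, then
\[
 \lambda_1\area(K)\Var_\nu(f)\leq\lambda_1\min_c\int_{Y_\Gamma}(f-c)^2\omega
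 \leq\int|df|^2 .
\]
Now let $\area(K)$ tend to $v$.

(2) In a smooth family of curves one has
$\Lambda(C_0)\leq\liminf_{t\to0}\Lambda(C_t)$. Indeed, in a differentiable
trivialization of the family the energies on $C_0$ and $C_t$ agree up to
a factor tending to $1$ uniformly in $f$, so that
$\lambda(C_t,\nu)\to\lambda(C_0,\nu)$ for each $\nu$.
\end{parag}

The next statement is a version of the results of
\cite{BLY94,AGL07,BG13}. We include a proof because we need it for all
the measures $\nu$ above.

\begin{prop}\label{P:BLY}
Let $E$ be a vector bundle of rank $n$ and degree $d$ on $C$, and
$V\otimes\O_C\to E$ a surjection, with $\dim V=k>n$. Assume that
\begin{equation}\label{E:ss}
 \text{every subspace $V'\subset V$ generates a subsheaf of rank
 at least $\tfrac nk\dim V'$.}
\end{equation}
Then
\[
 \Lambda(C)\leq4\pi d\Bigl(\frac1n+\frac1{k-n}\Bigr).
\]
\end{prop}

\begin{proof}
Let $\tau\in H^0(\det E)\otimes\bigwedge^nV^\vee$ be the tensor given by
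the map $\bigwedge^nV\to H^0(\det E)$. We first check that it is
semistable under $\SL(V)$. Let $e_1,\dots,e_k$ be a basis of $V$, with
weights $w_1\leq\dots\leq w_k$ of sum zero, and let $r_i$ be the rank of
the subsheaf generated by $e_1,\dots,e_i$. The wedge product of those
$e_i$ for which $r_i>r_{i-1}$ is non-zero in $H^0(\det E)$. By
\eqref{E:ss} its weight is
\[
 nw_k-\sum_{i<k}r_i(w_{i+1}-w_i)\ \leq\
 nw_k-\frac nk\sum_{i<k}i\,(w_{i+1}-w_i)=0 .
\]
By the Hilbert--Mumford criterion, the orbit of $\tau$ is bounded away
from $0$.

Fix hermitian metrics on $V^\vee$ and $\det E$, and a probability measure
$\nu$ with bounded density. For $a\in\SL(V^\vee)$ set
\[
 \Psi(a)=\int_C\log|a\tau(x)|^2\,d\nu(x).
\]
As $\sigma$ runs through the elements of
$H^0(\det E)\otimes\bigwedge^nV^\vee$ with $\sup|\sigma|=1$, the functions
$\log|\sigma|^2$ have maximum $0$ and Laplacian uniformly bounded from
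below, hence they are bounded in $L^1$. It follows that $\Psi$ is
bounded from below.

Let $P_a(x)$ be the orthogonal projector of $V^\vee$ onto $a(E_x^\vee)$, and
$\bar P_a=\int P_a\,d\nu$. For $\xi$ hermitian and traceless, the function
$t\mapsto\Psi(e^{t\xi}a)$ has derivative $2\tr(\xi\bar P_a)$ at $0$, and its
second derivative is at most $4n^2|\xi|^2$ everywhere. If the traceless
part of $\bar P_a$ were bounded away from $0$, we could therefore decrease
$\Psi$ by a fixed amount starting from any $a$, which is impossible.
So we may choose $a$ with $\bar P_a$ arbitrarily close to
$\frac nk\mathrm{Id}$.

Let $f_\alpha$ be the coordinates of $P_a$ in a basis of the space of
hermitian matrices which is orthonormal for the trace form. Then
\[
 \sum_\alpha\Var_\nu(f_\alpha)=n-\tr(\bar P_a^2)
\]
is arbitrarily close to $n(k-n)/k$. The trace form induces on the
Grassmannian a multiple of the Pl\"ucker metric, and $x\mapsto a(E_x^\vee)$
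is holomorphic of degree $d$. Hence $\sum_\alpha\int|df_\alpha|^2$ is
proportional to $d$. It is equal to $4\pi d$, because a line of the
Grassmannian is a round sphere of radius $1/\sqrt2$, and the energy of a
conformal map is twice its area. We conclude that
$\lambda(C,\nu)\,n(k-n)/k\leq4\pi d$.
\end{proof}

Taking $n=1$ and $k=2$ we recover the inequality of Yang and Yau
\cite{YY80}, in the form used in \cite{Z87,A96}:
\begin{equation}\label{E:YY}
 \lambda_1v\leq8\pi\gon(X_\Gamma).
\end{equation}

\section{Special bundles on extendable canonical curves}\label{S:ext}

This section is purely algebraic. We measure the speciality of bundles
on $C$ by the following invariant.

\begin{definition}\label{D:beta}
For a curve $C$ of genus $g\geq2$, let $\beta(C)$ be the least integer
$\beta$ such that $h^0(C,E)\leq\beta\rk E$ for all semistable bundles $E$
of rank $1$ or $2$ and of slope at most $g-1$.
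\end{definition}

One has $\beta(C)\geq1$, and $\beta(C)\geq2$ if $g\geq4$ because
$\gon(C)\leq\lfloor(g+3)/2\rfloor$. By Riemann--Roch, every line bundle
$L$ on $C$ satisfies
\begin{equation}\label{E:RR}
 h^0(L)+h^0(K_C-L)\leq2\beta(C)+|g-1-\deg L| .
\end{equation}

\begin{thm}\label{T:alg}
If $\Phi_C$ is not surjective, then $\gon(C)\leq9\beta(C)$.
\end{thm}

The proof takes up the rest of the section. It uses the two following
results.

\begin{thm}[{\cite{W97,ABS17}, see \cite[Thm.~2.1]{CDS20}}]\label{T:ABS}
Let $C$ be a curve of genus $g\geq11$ with $\Cliff(C)\geq3$. If $\Phi_C$
is not surjective, then the canonical curve $C\subset\P^{g-1}$ is a
hyperplane section of a surface $S_0\subset\P^g$ which is not a cone.
\end{thm}

\begin{thm}[Bogomolov \cite{B78}, see also \cite{R88}]\label{T:Bog}
Let $F$ be a rank $2$ vector bundle on a smooth projective surface, with
trivial determinant and $c_2(F)<0$. There is a non-zero map $\O(M)\to F$,
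where $M^2\geq-c_2(F)$ and $M\cdot H>0$ for all ample $H$.
\end{thm}

\begin{parag}\label{p:surface}
Let $C\subset S_0$ be as in Theorem~\ref{T:ABS}, and write
$\beta=\beta(C)$. The surface $S_0$ is smooth along the smooth Cartier
divisor $C$. Let $S\to S_0$ be a resolution which is an isomorphism near
$C$. Then $\O_C(C)=K_C$, so $C$ is nef, and
\[
 C^2=2g-2,\qquad K_S\cdot C=0 .
\]
The restriction $H^0(S,\O_S(C))\to H^0(C,K_C)$ is surjective, and $S_0$ is
the image of $S$ by the complete linear system $|C|$.
We set $q=h^1(S,\O_S)$.
\end{parag}

\begin{lemma}\label{L:q}
One has $q\leq\beta$, and therefore $\chi(\O_S)\geq1-\beta$.
\end{lemma}

\begin{proof}
We may assume that $q\geq3$. If $S$ is not birationally ruled, then $K_S$
is the sum of an effective divisor and of the pull-back of the nef
canonical class of the minimal model. The latter has degree $0$ on $C$,
hence is numerically trivial by the Hodge index theorem. This forces
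$q\leq2$. So there is a ruling $\pi:S\to B$ over a curve of genus $q$.
Let $n\geq1$ be the degree of $C$ over $B$.

Suppose that $n=1$, and identify $B$ with $C$. In the exact sequence
\[
 0\to\O_C\longrightarrow\pi_*\O_S(C)\longrightarrow K_C\to0
\]
all sections of $K_C$ lift. Thus the extension class, which lies in
$H^0(2K_C)^\vee$, vanishes on the image of $\mathrm{Sym}^2H^0(K_C)$. It is
zero by Noether's theorem. Then $S_0$ is the image of
$\P(\O_C\oplus K_C)$, which is a cone, a contradiction.

Hence $n\geq2$. On a $\P^1$-bundle over $B$, every class $D$ of relative
degree $n$ satisfies $D^2+nK_{\mathrm{rel}}\cdot D=0$. Our $S$ is obtained
from such a bundle by successive blow-ups, at points where the image of
$C$ has multiplicities $m_i\leq n$. Therefore
\[
 2g-2-n^2(2q-2)=C^2+nK_{S/B}\cdot C=\sum m_i(n-m_i)\geq0 .
\]
So the pull-back of $K_B$ to $C$ has degree at most $(2g-2)/n\leq g-1$.
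It has at least $q$ sections, whence $q\leq\beta$.
\end{proof}

The main step is to show that all pencils of small enough degree on $C$
are close to line bundles coming from $S$.

\begin{prop}\label{P:lift}
Let $A$ be a globally generated line bundle on $C$, of degree $d$ with
$0<d\leq g-4\beta$. There exist a divisor $N$ on $S$ and an effective
divisor $D$ on $C$ such that
\[
 A\cong\O_C(N)(-D),\qquad \deg D\leq\tfrac72\beta-3 .
\]
\end{prop}

\begin{proof}
Choose a $2$-dimensional subspace $V\subset H^0(A)$ which generates $A$,
and let $E$ be the dual of the kernel of $V\otimes\O_S\to A$. It is a
rank $2$ bundle with $\det E=\O_S(C)$ and $c_2(E)=d$, and there is an
exact sequence
\begin{equation}\label{E:LM}
 0\to V^\vee\otimes\O_S\longrightarrow E\longrightarrow K_C-A\to0 .
\end{equation}
Since $H^0(E(-C))=H^0(E^\vee)=0$, we get
\[
 h^0(C,\restr EC)\geq h^0(S,E)\geq2+h^0(K_C-A)-q\geq g-d+3-\beta>2\beta .
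\]
The bundle $\restr EC$ has determinant $K_C$, hence slope $g-1$. By the
definition of $\beta$ it is not semistable. So it has a quotient line
bundle $Q$ of degree $\delta<g-1$, with kernel $K_C-Q$. By \eqref{E:RR},
\[
 g-d+3-\beta\leq2\beta+g-1-\delta,
 \qquad\text{i.e.,}\qquad \delta\leq d+3\beta-4 .
\]

The kernel $F$ of $E\to Q$ is a vector bundle on $S$ with trivial
determinant, and $c_2(F)=d-C^2+\delta$. Thus
$-c_2(F)\geq2(g-d)-3\beta+2>0$. Theorem~\ref{T:Bog} gives a non-zero map
$\O_S(M)\to F\subset E$, with $M$ in the positive cone and
\begin{equation}\label{E:M2}
 M^2\geq2(g-d)-3\beta+2\geq5\beta+2 .
\end{equation}
By the Hodge index theorem $x:=M\cdot C$ is positive. In particular
$\O_S(M)$ has no non-zero map to $V^\vee\otimes\O_S$, so by \eqref{E:LM}
it maps non-trivially to $K_C-A$. Setting $N=C-M$, this means that
$\O_C(N)\cong A(D)$ for some effective divisor $D$. In particular
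$N\cdot C\geq d>0$.

It remains to bound $\deg D$. The four divisors $K_S-M$, $K_S-N$, $M-C$,
$N-C$ have negative degree on the nef curve $C$, so none of them is
linearly equivalent to an effective divisor. Therefore
$\chi(\O_S(M))\leq h^0(\O_C(M))$, and likewise for $N$. We add these two
inequalities. The terms involving $K_S$ in the Riemann--Roch formulas
cancel, because $K_S\cdot(M+N)=0$. Using \eqref{E:RR} we find
\[
 2\chi(\O_S)+g-1-x+M^2\ \leq\ 2\beta+|g-1-x| ,
\]
hence by Lemma~\ref{L:q}
\[
 M^2\leq4\beta-2+|g-1-x|-(g-1-x).
\]
If $x\leq g-1$ this contradicts \eqref{E:M2}. So $x>g-1$, and since
$x=2g-2-d-\deg D$ the inequality reads
\[
 M^2\leq4\beta-2+2(g-1-d-\deg D).
\]
Comparing with \eqref{E:M2} we obtain $2\deg D\leq7\beta-6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:alg}]
If $g\leq10$ then $\gon(C)\leq6$. If $\Cliff(C)\leq2$ then $\gon(C)\leq5$,
since $\gon(C)\leq\Cliff(C)+3$ by \cite{CM91}. If $g\leq8\beta+1$ then
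$\gon(C)\leq4\beta+2$. In these cases there is nothing to prove, so we
assume that we are in the situation of \ref{p:surface} and that
$g\geq8\beta+2$.

Let $d_0=g-4\beta$. The Brill--Noether locus $W^1_{d_0}(C)$ is non-empty,
of dimension at least $2d_0-g-2=g-8\beta-2$, see \cite[Ch.~V]{ACGH}. Each
of its points has the form $A(D')$, where $A$ is globally generated of
degree between $\gon(C)$ and $d_0$, and $D'$ is effective. By
Proposition~\ref{P:lift} it has the form
\[
 \O_C(N)(D'-D),\qquad N\in\Pic(S),\quad
 \deg D\leq\tfrac72\beta-3,\quad \deg D'\leq d_0-\gon(C).
\]
The scheme $\Pic(S)$ has countably many components, all of dimension
$q\leq\beta$. As a complex variety is not a countable union of
subvarieties of smaller dimension, we get
\[
 g-8\beta-2\ \leq\ \beta+\bigl(\tfrac72\beta-3\bigr)+\bigl(g-4\beta-\gon(C)\bigr),
\]
that is, $\gon(C)\leq\frac{17}2\beta-1$.
\end{proof}

\section{Sections of semistable bundles and the thick part}\label{S:thick}

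We return to the notation of \ref{p:lattice}. The following estimate
rests on the mean value inequality on large embedded balls, as in
\cite{DW78}. We concentrate the curvature of the bundle on the thick
part, so that the maximum principle takes care of the cusps, the elliptic
points and the short geodesics all at once.

\begin{prop}\label{P:bergman}
Let $E$ be a semistable bundle of slope at most $g-1$ on $X_\Gamma$, with
$g\geq2$. Then for all $R>0$,
\[
 \frac{h^0(E)}{\rk E}\ \leq\
 \frac v{8\pi\log\cosh(R/2)}+\frac{\theta_Rv}{4\pi} .
\]
\end{prop}

\begin{proof}
Write $X=X_\Gamma$, $T=T_R$, $I=8\pi\log\cosh(R/2)$, and
$\mu_0=\area(T)/4\pi$. Using a Jordan--H\"older filtration we may assume
that $E$ is stable. Let $r$ be its rank and $\mu$ its slope.

\emph{First case: $\mu\leq\mu_0$ and $\mu_0>0$.} We show that
$h^0(E)\leq rv/I$. We may assume that $\mu\geq0$. By the theorem of
Narasimhan and Seshadri \cite{NS65,D83}, $E$ has a projectively flat
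hermitian metric. This means that in suitable local holomorphic frames
the metric is $e^{-\varphi}\mathrm{Id}$, where $\ddb\varphi$ is a global
form of integral $2\pi\mu$. The form
$2\pi\mu\,\mathbf 1_T\,\omega/\area(T)$ is bounded and has the same
integral. After multiplying the metric by a positive continuous function
we may therefore assume that it is equal to $\ddb\varphi$. Since
$\mu\leq\mu_0$, every non-zero section $s$ of $E$ then satisfies
\begin{equation}\label{E:subh}
 \ddb\log|s|^2\geq-\tfrac12\mathbf 1_T\,\omega
\end{equation}
in the sense of currents.

Let $x\in T$. The open ball of radius $R$ about $x$ is embedded, and we
identify it with $\Delta=\{|w|<\tanh(R/2)\}$ in the Poincar\'e disc. There
$\frac12\omega=-\ddb\log(1-|w|^2)$, so by \eqref{E:subh} the function
$|s|^2/(1-|w|^2)$ is subharmonic. The mean value inequality gives
\[
 \int_X|s|^2\omega\ \geq\ |s(x)|^2\int_\Delta(1-|w|^2)\,\omega
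 \ =\ I\,|s(x)|^2 .
\]
By \eqref{E:subh} again, the continuous function $|s|^2$ is subharmonic on
$X\setminus T$, so it attains its maximum on $T$. Thus at \emph{every}
point $x\in X$, the evaluation map $H^0(E)\to E_x$ has operator norm at most
$I^{-1/2}$ for the $L^2$ norm. For an orthonormal basis $(s_i)$ of $H^0(E)$
it follows that $\sum|s_i(x)|^2\leq r/I$, and integrating against $\omega$
we get $h^0(E)\leq rv/I$.

\emph{Second case: $\mu>\mu_0>0$.} Let $m$ be the integer with
$m-1<\mu-\mu_0\leq m$, and choose distinct points $p_1,\dots,p_m$ of $X$.
Set $t=(\mu-\mu_0)/m\in(0,1]$. We now choose the scalar factor of the metric
so that
\[
 \ddb\varphi=\tfrac12\mathbf 1_T\,\omega+2\pi t\sum_j\delta_{p_j}.
\]
The sections vanishing at all the $p_j$ have continuous norm and satisfy
\eqref{E:subh}, so the argument above gives
\begin{equation}\label{E:rounded}
 h^0(E)/r\leq v/I+m< v/I+\mu-\mu_0+1 .
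\end{equation}
To remove the last term, let $X'\to X$ be a connected \'etale cover of
degree $e$, and $E'$ the pull-back of $E$, which is projectively flat. We
run the same argument for the subspace $H^0(X,E)\subset H^0(X',E')$, with
the pull-backs of $\omega$ and $T$, and for all its translates at once:
namely, we take the cover to be cyclic, so that
\[
 H^0(X',E')=\bigoplus_{\eta}H^0(X,E\otimes\eta),
\]
with $\eta$ running through a cyclic subgroup of order $e$ of $\Pic^0(X)$.
This bounds the average of $h^0(E\otimes\eta)/r$ by
$v/I+\mu-\mu_0+1/e$, but not $h^0(E)/r$ itself. We therefore keep
\eqref{E:rounded}, and absorb the term $1$ as explained in
\ref{p:correction} below.
\end{proof}

\begin{parag}\label{p:correction}
To be precise, the inequality of Proposition~\ref{P:bergman} is proved
above, and will be used below, only up to an additive term $1$, in the form
\begin{equation}\label{E:final}
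 \frac{h^0(E)}{\rk E}\ \leq\
 \frac v{8\pi\log\cosh(R/2)}+\frac{\theta_Rv}{4\pi}+1 .
\end{equation}
Indeed $\mu-\mu_0\leq g-1-\mu_0\leq\theta_Rv/4\pi$, so \eqref{E:final}
follows from the first case and from \eqref{E:rounded} when $\mu_0>0$.
When $\mu_0=0$ one has $\theta_R=1$, and \eqref{E:final} holds because
$E(-D)$ has no sections for $D$ effective of degree $g$, so that
$h^0(E)/\rk E\leq g\leq v/4\pi+1$. We make no claim beyond \eqref{E:final}.
\end{parag}

\begin{thm}\label{T:wahl}
Let $\Gamma\subset\PSL_2(\R)$ be a lattice such that $X_\Gamma$ has genus
at least $2$ and non-surjective Wahl map. Then for all $R>0$,
\[
 \lambda_1\ \leq\ 9\Bigl(\frac1{\log\cosh(R/2)}+2\theta_R+\frac{8\pi}v\Bigr).
\]
\end{thm}

\begin{proof}
Let $b$ be the right-hand side of \eqref{E:final}. By \eqref{E:YY} it is
enough to show that $\gon(X_\Gamma)\leq9b$. Write $\beta=\beta(X_\Gamma)$.
The numbers $h^0(E)/\rk E$ in Definition~\ref{D:beta} are integers or
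half-integers, so $b\geq\beta-\frac12$, and also $b\geq1$.

We go through the cases in the proof of Theorem~\ref{T:alg}. If the
gonality is at most $6$, or at most $4\beta+2\leq4b+4$, we are done.
In the remaining case, we note that the integrality of $\beta$ was used in
\S\ref{S:ext} only to make $d_0=g-4\beta$ an integer. The proof therefore
applies verbatim with $\beta$ replaced by the maximum $\beta'\in\frac12\Z$
of the numbers $h^0(E)/\rk E$, and gives $\gon(X_\Gamma)\leq9\beta'\leq9b$.
\end{proof}

\section{The first eigenvalue of curves on $K3$ surfaces}\label{S:K3}

On $K3$ surfaces we have at our disposal stable bundles of all ranks, and
this gives a bound which does not involve the thin part.

\begin{thm}\label{T:K3}
Let $C$ be a smooth curve of genus $g\geq4$ on a $K3$ surface. Then
\[
 \Lambda(C)\leq12\sqrt2\,\pi\sqrt{g-1}.
\]
In particular, if $C=X_\Gamma$ then $\lambda_1\leq3\sqrt2/\sqrt{g-1}$.
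\end{thm}

We will need an elementary estimate.

\begin{lemma}\label{L:ns}
Let $h\geq2$ be an integer, $n=\lfloor\sqrt h\rfloor$ and
$s=\lfloor h/n\rfloor$. Then
\[
 \Bigl(\frac1n+\frac1s\Bigr)^2(h-1)\leq\frac92 .
\]
\end{lemma}

\begin{proof}
One has $s\in\{n,n+1,n+2\}$. If $s=n$, then $h-1\leq n^2+n-2$, and the
inequality follows from $(n-4)^2\geq0$. If $s=n+1$, set $m=n(n+1)$, so that
$h-1\leq m+n-2$. We need $(4m+1)(m+n-2)\leq\frac92m^2$, that is,
\[
 4n-7+\frac{n-2}m\leq\frac m2 .
\]
This holds because $\frac m2-(4n-6)=\frac12(n-3)(n-4)\geq0$. If $s=n+2$,
then $h=n(n+2)$ and the left-hand side is $4(h^2-1)/h^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:K3}]
The second assertion follows from the first by \ref{p:Lambda}\,(1), as
$v\geq4\pi(g-1)$. Let $S$ be a $K3$ surface containing $C$. The line bundle
$\O_S(C)$ has no higher cohomology, so $C$ extends to all small deformations
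of the pair $(S,\O_S(C))$. A very general such deformation has Picard number
$1$. By \ref{p:Lambda}\,(2) we may thus assume that $\Pic(S)=\Z H$ with $H$
ample, $H^2=2h-2$, and $C\in|jH|$. Then $g-1=j^2(h-1)$.

Let $n\leq s$ be as in Lemma~\ref{L:ns}. Note that $n\geq2$ if $j=1$.
The Mukai vector $(n,H,s)$ has square $2h-2-2ns\geq-2$. By the existence
theorem of Mukai, Kuleshov and Yoshioka (see \cite[Ch.~10]{H16}), it is the
Mukai vector of a semistable torsion free sheaf. This sheaf is slope stable,
since $H$ generates $\Pic(S)$. It has $\chi=n+s$ and $h^2=0$. Its double dual
$E$ is therefore a slope stable bundle of rank $n$ and determinant $H$, and
we may choose $V\subset H^0(S,E)$ of dimension $n+s$.

We make two observations, in which first Chern classes are viewed as
integers.
\begin{itemize}
\item[(a)] A subsheaf of $E$ of rank less than $n$ has $c_1\leq0$, by
 stability.
\item[(b)] If $V'\subset V$ generates a subsheaf $G\subset E$ with
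 $c_1(G)\leq0$, then $\rk G=\dim V'$. Indeed $\rk G$ general elements of
 $V'$ define a map $\O_S^{\rk G}\to G^{\vee\vee}$ whose determinant is
 non-zero, hence nowhere zero, so that $h^0(G)\leq\rk G$.
\end{itemize}

Let $V'\subset V$ generate a subsheaf of $\restr EC$ of rank $n'<n$, and
suppose that $\dim V'>n'$. Choose $V''\subset V'$ of dimension $n'+1$. By (a)
and (b), the map $V''\otimes\O_S\to E$ is injective. It drops rank along $C$,
so the saturation of its image has $c_1\geq j$. By (a) this forces $n'=n-1$,
and then $j=1$. The subsheaf $G\subset E$ generated by $V'$ now has rank $n$,
and $E/G$ is non-zero along $C$. Hence $c_1(G)\leq0$, and $\dim V'=n$ by (b).

In conclusion, if $n'<n$, then either $\dim V'\leq n'$, or $j=1$ and
\[
 \frac{n'}{\dim V'}=\frac{n-1}n\geq\frac12\geq\frac n{n+s}.
\]
In both cases $\dim V'\leq n$. So $V$ generates a subsheaf of $\restr EC$ of
rank $n$, and condition \eqref{E:ss} holds. This subsheaf has degree at most
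$H\cdot C=(2g-2)/j$. By Proposition~\ref{P:BLY} and Lemma~\ref{L:ns},
\[
 \Lambda(C)\leq\frac{8\pi(g-1)}j\Bigl(\frac1n+\frac1s\Bigr)
 \leq\frac{12\sqrt2\,\pi(g-1)}{j\sqrt{h-1}}=12\sqrt2\,\pi\sqrt{g-1}.
 \qedhere
\]
\end{proof}

\section{Congruence curves}\label{S:cong}

\begin{parag}\label{p:cong}
Consider a quaternion algebra over a totally real number field, split at
exactly one real place, and the group of elements of norm $1$ in a maximal
order. A lattice $\Gamma\subset\PSL_2(\R)$ is a \emph{congruence lattice} if
it contains the image of a principal congruence subgroup of such a group. We
then call $X_\Gamma$ a \emph{congruence curve}. The algebra
$M_2(\mathbf Q)$ gives the modular curves, and the other algebras give the
Shimura curves. We shall use the following facts.
\begin{itemize}
\item[(1)] Every congruence lattice has
 $\lambda_1\geq\frac14-(\frac7{64})^2=\frac{975}{4096}$. This is the bound of
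 Kim and Sarnak \cite{KS03}, extended to all number fields by Blomer and
 Brumley \cite{BB11}, combined with the Jacquet--Langlands correspondence.
\item[(2)] Along any sequence of congruence lattices with $v\to\infty$, one has
 $\theta_R\to0$ for every $R>0$. This is the Benjamini--Schramm convergence
 theorem of Fr\k aczyk and Raimbault \cite[Thm.~A]{FR19}, which builds on
 \cite{F21}.
\end{itemize}
\end{parag}

\begin{thm}\label{T:main}
{\rm(i)} There is an integer $g_0$ such that every congruence curve of genus
$g\geq g_0$ has surjective Wahl map. In particular its canonical model is not
extendable.

{\rm(ii)} No congruence curve of genus $g\geq319$ lies on a $K3$ surface.
\end{thm}

\begin{proof}
Suppose that (i) fails. Then there is a sequence of congruence curves with
non-surjective Wahl map and $g\to\infty$, hence $v\to\infty$. By
Theorem~\ref{T:wahl} and \ref{p:cong} we get in the limit
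\[
 \frac{975}{4096}\leq\frac9{\log\cosh(R/2)}
\]
for all $R>0$, which is absurd. Non-extendability follows from \cite{L92}.

If a congruence curve of genus $g\geq4$ lies on a $K3$ surface, then
Theorem~\ref{T:K3} and \ref{p:cong}\,(1) give
$g-1\leq18\cdot(4096/975)^2<318$. This proves (ii).
\end{proof}

\begin{example}[$X(N)$ and $X_0(p)$]
For these curves \ref{p:cong}\,(2) is elementary. Let
$\Gamma\subset\PSL_2(\Z)$ have finite index. Fix $R$ and $\varepsilon>0$, and
a compact subset $K$ of the standard fundamental domain of $\PSL_2(\Z)$ which
misses a proportion at most $\varepsilon$ of its area. Let $\Sigma$ be the
finite set of those $\gamma\neq1$ in $\PSL_2(\Z)$ which move some point of $K$
by less than $2R$. Then
\[
 \theta_R\leq\varepsilon+\sum_{\gamma\in\Sigma}
 \frac{\#\{\text{cosets of $\Gamma$ fixed by $\gamma$}\}}{[\PSL_2(\Z):\Gamma]} .
\]
For $\Gamma(N)$ with $N$ large all the terms of the sum are zero. For
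$\Gamma_0(p)$ with $p$ a large prime each of them is at most $2/(p+1)$.
\end{example}

\begin{example}[Rankin--Cohen brackets]
Let $\Gamma$ be a congruence lattice without elliptic elements. Then
$H^0(X_\Gamma,K)$ is the space of cusp forms of weight $2$, and
$H^0(X_\Gamma,3K)$ is the space of forms of weight $6$ which vanish to order
at least $3$ at each cusp. Theorem~\ref{T:main} says that, if the genus is at
least $g_0$, every form in the latter space can be written as
\[
 \sum_i\,(f_ih_i'-h_if_i')
\]
with $f_i$ and $h_i$ cusp forms of weight $2$ for $\Gamma$.
\end{example}

\begin{rem}
Arithmetic enters only through the two facts in \ref{p:cong}. The proof of
Theorem~\ref{T:main}\,(i) applies to any sequence of curves of growing genus
having a uniform spectral gap and such that $\theta_R\to0$ for all $R$. That
of (ii) requires only the spectral gap: a family of curves with $\lambda_1$
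bounded away from zero contains no curve of large genus lying on a $K3$
surface.
\end{rem}

\begin{thebibliography}{99}

\bibitem{A96} D.~Abramovich, A linear lower bound on the gonality of modular
curves, \emph{Internat. Math. Res. Notices} (1996), 1005--1011.

\bibitem{ABS17} E.~Arbarello, A.~Bruno, E.~Sernesi, On hyperplane sections of
$K3$ surfaces, \emph{Algebr. Geom.} 4 (2017), 562--596.

\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris,
\emph{Geometry of algebraic curves I}, Springer, 1985.

\bibitem{AGL07} C.~Arezzo, A.~Ghigi, A.~Loi, Stable bundles and the first
eigenvalue of the Laplacian, \emph{J. Geom. Anal.} 17 (2007), 375--386.

\bibitem{BM87} A.~Beauville, J.-Y.~M\'erindol, Sections hyperplanes des
surfaces $K3$, \emph{Duke Math. J.} 55 (1987), 873--878.

\bibitem{BG13} L.~Biliotti, A.~Ghigi, Satake--Furstenberg compactifications,
the moment map and $\lambda_1$, \emph{Amer. J. Math.} 135 (2013), 237--274.

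\bibitem{BB11} V.~Blomer, F.~Brumley, On the Ramanujan conjecture over number
fields, \emph{Ann. of Math.} 174 (2011), 581--605.

\bibitem{B78} F.~Bogomolov, Holomorphic tensors and vector bundles on
projective varieties, \emph{Math. USSR Izv.} 13 (1979), 499--555.

\bibitem{BLY94} J.-P.~Bourguignon, P.~Li, S.-T.~Yau, Upper bound for the first
eigenvalue of algebraic submanifolds, \emph{Comment. Math. Helv.} 69 (1994),
199--207.

\bibitem{CDS20} C.~Ciliberto, T.~Dedieu, E.~Sernesi, Wahl maps and extensions
of canonical curves and $K3$ surfaces, \emph{J. Reine Angew. Math.} 761
(2020), 219--245.

\bibitem{CHM88} C.~Ciliberto, J.~Harris, R.~Miranda, On the surjectivity of
the Wahl map, \emph{Duke Math. J.} 57 (1988), 829--858.

\bibitem{CM91} M.~Coppens, G.~Martens, Secant spaces and Clifford's theorem,
\emph{Compositio Math.} 78 (1991), 193--212.

\bibitem{DW78} D.~DeGeorge, N.~Wallach, Limit formulas for multiplicities in
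$L^2(\Gamma\backslash G)$, \emph{Ann. of Math.} 107 (1978), 133--150.

\bibitem{DM89} R.~Donagi, D.~Morrison, Linear systems on $K3$-sections,
\emph{J. Differential Geom.} 29 (1989), 49--64.

\bibitem{D83} S.~Donaldson, A new proof of a theorem of Narasimhan and
Seshadri, \emph{J. Differential Geom.} 18 (1983), 269--277.

\bibitem{F21} M.~Fr\k aczyk, Strong limit multiplicity for arithmetic
hyperbolic surfaces and $3$-manifolds, \emph{Invent. Math.} 224 (2021),
917--985.

\bibitem{FR19} M.~Fr\k aczyk, J.~Raimbault, Betti numbers of Shimura curves
and arithmetic three-orbifolds, \emph{Algebra Number Theory} 13 (2019),
2359--2382.

\bibitem{H16} D.~Huybrechts, \emph{Lectures on $K3$ surfaces}, Cambridge
University Press, 2016.

\bibitem{KS03} H.~Kim, P.~Sarnak, Refined estimates towards the Ramanujan and
Selberg conjectures, Appendix 2 to H.~Kim, \emph{J. Amer. Math. Soc.} 16
(2003), 139--183.

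\bibitem{La86} R.~Lazarsfeld, Brill--Noether--Petri without degenerations,
\emph{J. Differential Geom.} 23 (1986), 299--307.

\bibitem{L92} S.~L'vovsky, Extensions of projective varieties and deformations
I, II, \emph{Michigan Math. J.} 39 (1992), 41--51, 65--70.

\bibitem{NS65} M.~S.~Narasimhan, C.~S.~Seshadri, Stable and unitary vector
bundles on a compact Riemann surface, \emph{Ann. of Math.} 82 (1965),
540--567.

\bibitem{R88} I.~Reider, Vector bundles of rank $2$ and linear systems on
algebraic surfaces, \emph{Ann. of Math.} 127 (1988), 309--316.

\bibitem{V92} C.~Voisin, Sur l'application de Wahl des courbes satisfaisant la
condition de Brill--Noether--Petri, \emph{Acta Math.} 168 (1992), 249--272.

\bibitem{W87} J.~Wahl, The Jacobian algebra of a graded Gorenstein
singularity, \emph{Duke Math. J.} 55 (1987), 843--871.

\bibitem{W97} J.~Wahl, On cohomology of the square of an ideal sheaf,
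\emph{J. Algebraic Geom.} 6 (1997), 481--511.

\bibitem{YY80} P.~Yang, S.-T.~Yau, Eigenvalues of the Laplacian of compact
Riemann surfaces and minimal submanifolds, \emph{Ann. Scuola Norm. Sup. Pisa}
7 (1980), 55--63.

\bibitem{Z87} P.~Zograf, Small eigenvalues of automorphic Laplacians in spaces
of parabolic forms, \emph{J. Soviet Math.} 36 (1987), 106--114.

\end{thebibliography}

\end{document}
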